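\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill $\Box$ \medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tu}{\widetilde{u}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{large}
\noindent\textbf{Unique Determination of Surfaces of Mixed Curvature and the Problem of Bending in the Small}
\end{large}

\bigskip

\small
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract.} We study two classical questions on the extent to which a surface in $\R^{3}$ is fixed by its metric: whether a smooth surface can always be bent near a given point, and which closed surfaces are determined by their metrics. We prove that a generic compact surface, with or without boundary, whose curvature is negative in finitely many discs (at least one) and positive outside them, is determined by its metric among immersions of a fixed finite differentiability. As a first consequence, there is a smooth surface which cannot be bent near one of its points, although that point is not flat. As a second, every closed orientable surface is a $C^{1}$ limit of smooth surfaces which are determined by their metrics.\bigskip

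\noindent\textit{Mathematics Subject Classification}: 53A05, 53C24, 35M10

\bigskip

\noindent\hrulefill
\normalsize

\section{Introduction}

Fix a point on a smooth surface in $\R^{3}$. The problem of bending in the small asks whether the surface can be deformed nontrivially near this point with no change in its metric. We call an immersion $u$ \textit{uniquely determined in the class} $C^{k}$ if every $C^{k}$ immersion inducing the same metric differs from $u$ by an isometry of $\R^{3}$. Such a surface has no nontrivial bending of class $C^{k}$.

The classical theory concerns analytic surfaces. These can be bent near any point which is not flat, that is, at which the second fundamental form is nonzero [19]. Efimov [4] discovered flat points near which no analytic bending exists. For certain flat points surrounded by positive curvature, Usmanov [20] also excluded infinitesimal bendings of class $C^{\infty}$. In contrast, Meziani [12] constructed infinitesimal bendings of every finite class $C^{k}$ for a family of positively curved surfaces with flat points. A survey may be found in [17]. To our knowledge, no smooth surface has been shown to be unbendable in the small in a class of finite differentiability, or in the class $C^{\infty}$ at a point which is not flat. We give an example with both properties.\medskip

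\noindent\textbf{Theorem 1.1.} \textit{There exist an integer $k$, a $C^{\infty}$ surface in $\R^{3}$, and a point on it which is not flat, such that this point has arbitrarily small neighborhoods which are uniquely determined in the class $C^{k}$.}\medskip

Thus there is a smooth germ of a metric with exactly one local isometric embedding, up to congruence. An analytic germ always has infinitely many, by the Cauchy-Kovalevskaya theorem. A smooth germ with none has recently been announced in [15].

The corresponding question in the large is to decide which closed surfaces are uniquely determined. Cohn-Vossen [2] proved this for ovaloids. It was proved for tight surfaces by Alexandrov [1] in the analytic case, and by Nirenberg [14] and Han and Khuri [6] under nondegeneracy conditions. There are smooth closed surfaces which are not uniquely determined (see [18]), and Ghomi, Qiu, Raffaelli, and Zhang [5] have found tight ones. The positive results just mentioned place strong restrictions on the shape of the surface. We show that any shape can be approximated.\medskip

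\noindent\textbf{Theorem 1.2.} \textit{Every smooth immersion into $\R^{3}$ of a closed connected orientable surface is a $C^{1}$ limit of smooth immersions which are uniquely determined in the class $C^{\infty}$.}\medskip

Both theorems come from one general result. Let $K$ denote the Gaussian curvature. By an \textit{island} we mean a closed disc $D$ in the interior of the surface such that $K<0$ inside $D$, while $K=0$ and $dK\neq 0$ on $\partial D$. Let $M$ be a compact connected surface, with or without boundary. Let $\mathcal{U}(M)$ be the set of smooth immersions of $M$ for which $\{K\leq 0\}$ is a nonempty finite union of islands. This set is open in the $C^{\infty}$ topology.\medskip

\noindent\textbf{Theorem 1.3.} \textit{There is an absolute constant $k$ such that the immersions which are uniquely determined in the class $C^{k}$ form a residual subset of $\mathcal{U}(M)$. Moreover, any member of $\mathcal{U}(M)$ can be made uniquely determined in this class by an arbitrarily $C^{\infty}$-small perturbation supported in its islands.}\medskip

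\noindent\textbf{Remark.} 1) \textit{No boundary condition is imposed in theorem} 1.3. \textit{By lemma} 5.1 \textit{below, every compact connected surface of positive curvature is a $C^{1}$ limit of members of $\mathcal{U}(M)$.}

2) \textit{We do not compute $k$, and the method does not reach $k=2$. Theorem} 1.2 \textit{asserts only $C^{1}$ density. We do not decide whether a $C^{\infty}$-generic closed surface outside $\mathcal{U}(M)$ is uniquely determined.}\medskip

Near the boundary of an island, the linearized equation of isometric embedding has principal part
\begin{equation*}
a_{11}\partial_{x}^{2}+\partial_{y}^{2},
\end{equation*}
where $a_{11}$ is a positive multiple of $K$. Our starting point is the way in which Khuri [9, lemmas 2.2 and 2.3] treats such operators. He takes the multiplier in the energy integral from the perturbed operator itself, its main term being $(\partial_{y}a_{11})\partial_{y}$. This produces the square of a derivative of the degenerate coefficient. The resulting estimate requires only a nondegeneracy condition which survives perturbation, and he uses it to construct embeddings.

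We use the same idea to exclude embeddings. Here the operator belongs to an unknown second immersion, so the nondegeneracy condition has to be intrinsic. A multiplier of order $-1/2$ built from $dK$ needs only $dK\neq 0$. Combined with a time function on the island, it yields lemma 2.3, according to which a source inside the island can emit no waves of high frequency. The obstruction is similar in spirit to that found by Morawetz [13] for transonic flow. Related escape functions for self-adjoint operators on surfaces were constructed by Colin de Verdi\`{e}re [3].

The linear estimate is proved in $\S 2$. In $\S 3$ we pass to the nonlinear problem by a counting argument, of the kind used by Mandache [11] in inverse problems. Unique continuation is treated in $\S 4$, where the proof of theorem 1.3 is completed. The surfaces of theorems 1.1 and 1.2 are constructed in $\S 5$.

\section{The Linear Estimate}

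Let $U$ be an immersion with metric $g$, unit normal $n$, and second fundamental form $h=\nabla^{2}U\cdot n$. Let $a^{ij}$ be the tensor $(\tr h)g-h$ with its indices raised. It is divergence free by the Codazzi equations. Put
\begin{equation*}
P\rho=\nabla_{i}(a^{ij}\nabla_{j}\rho),\qquad p(\xi)=a^{ij}\xi_{i}\xi_{j}.
\end{equation*}
The operator $P$ is formally self-adjoint, with principal symbol $-p$. For a symmetric tensor $e$, let
\begin{equation*}
\mathcal{G}e=\dv\dv e-\Delta\tr e-K\tr e.
\end{equation*}

\noindent\textbf{Lemma 2.1.} \textit{If $v=dU(V)+\rho n$ and $e=\sym(dU\cdot dv)$, then}
\begin{equation}\label{lin}
\sym\nabla V-\rho h=e,\qquad P\rho+K(\tr h)\rho+V(K)=\mathcal{G}e.
\end{equation}

\noindent\textit{Proof.} The first equation follows by differentiating $v$. Since $\mathcal{G}e$ is the variation of $K$ when $g$ varies by $2e$, we have $\mathcal{G}(\sym\nabla V)=V(K)$. Also $\mathcal{G}(-\rho h)=\nabla_{i}\nabla_{j}(\rho a^{ij})+K(\tr h)\rho$, and the first term on the right is $P\rho$.\qed

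For the rest of this section $U_{0}$ is a $C^{r}$ immersion with an island $D$, where $r\geq 10$ is an absolute constant to be fixed in lemma 2.3. On $\partial D$ we have $h\neq 0$, because $dK\neq 0$. As $\partial D$ is connected, we may choose $n$ so that the principal curvatures satisfy $\kappa_{1}>0\geq\kappa_{2}$ on $D$. Choose open discs
\begin{equation*}
D\subset\Omega\Subset\Omega_{1}\Subset\Omega_{2}
\end{equation*}
such that $\kappa_{1}>\max(\kappa_{2},0)$ on $\overline{\Omega}_{2}$ and $K>0$ on $\overline{\Omega}_{2}-D$. On $\overline{\Omega}_{2}$ there is then an orthonormal frame $X_{1},X_{2}$ of principal directions. With $\xi_{i}=\xi(X_{i})$,
\begin{equation*}
p=\kappa_{2}\xi_{1}^{2}+\kappa_{1}\xi_{2}^{2}.
\end{equation*}

The same holds for any $U$ near $U_{0}$, with an island close to $D$. Here and below, ``near'' means in a ball of $C^{r}(\overline{\Omega}_{2})$ about $U_{0}$, whose radius may be decreased finitely many times. Constants are uniform in this ball. We identify $\Omega_{2}$ with a plane domain, and write $\|\cdot\|$ and $\|\cdot\|_{s}$ for the norms of $L^{2}$ and $H^{s}$.\medskip

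\noindent\textbf{Lemma 2.2.} \textit{For $U$ near $U_{0}$ there is a function $t\in C^{r-2}(\overline{\Omega}_{1})$, depending continuously on $U$ and smooth if $U$ is smooth, such that $X_{2}t=0$ and $X_{1}t>0$.}\medskip

\noindent\textit{Proof.} The field $X_{2}$ has no zeros in the disc $\overline{\Omega}_{2}$. By the Poincar\'{e}-Bendixson theorem, each point of $\overline{\Omega}_{1}$ lies on an orbit segment with both ends in $\Omega_{2}-\overline{\Omega}_{1}$. Thicken this segment to a flow box whose ends lie outside $\overline{\Omega}_{1}$. In the box choose a first integral $\tau$ of $X_{2}$ with $X_{1}\tau>0$. Let $\chi\geq 0$ have compact support in the interior of the range of $\tau$, with $\chi(\tau)>0$ on the segment. Then $\chi(\tau)d\tau$, extended by zero, is a closed form near $\overline{\Omega}_{1}$.

A finite sum of such forms is positive on $X_{1}$ throughout $\overline{\Omega}_{1}$, and we let $t$ be a primitive of it. The finitely many flow boxes persist, and vary continuously, when $U$ is perturbed.\qed

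Let $z_{0}$ be an interior point of $D$, and let $B'$ be an open neighborhood of $z_{0}$ whose closure lies inside $D$. Let $\phi_{1},\phi_{2}\in C^{\infty}(\overline{\Omega}_{1})$ vanish near $\overline{B'}$. Suppose that $\phi_{1}=1$ near $\partial D$, and that $\phi_{2}$ has compact support inside $D$.\medskip

\noindent\textbf{Lemma 2.3 (Basic Estimate).} \textit{If the absolute constant $r$ is large enough, there exist a neighborhood $B\subset B'$ of $z_{0}$ and a constant $C$ such that}
\begin{equation}\label{basic}
\|\phi_{1}\rho\|_{1/4}+\|\phi_{2}\rho\|_{1/2}\leq C\big(\|P\rho\|_{L^{2}(\Omega-B)}+\|\rho\|\big)
\end{equation}
\textit{for all $U$ near $U_{0}$ and all $\rho\in C^{2}_{c}(\Omega)$.}\medskip

The essential feature of (\ref{basic}) is that the values of $P\rho$ in $B$ do not appear.\medskip

\noindent\textit{Proof.} By approximation it suffices to treat smooth $U$ and $\rho$, with uniform constants. Let $H_{p}=\partial_{\xi}p\cdot\partial_{x}-\partial_{x}p\cdot\partial_{\xi}$. Subscripts $1,2$ on $f$ and $K$ denote derivatives along $X_{1},X_{2}$.

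We first flatten the time function near $z_{0}$. Normalize $t(z_{0})=0$. Choose a smooth $\psi$ equal to $1$ near $z_{0}$ and to $-1$ outside a compact subset of $B'$. Choose a smooth $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi'>0$ on $(0,\infty)$. Set
\begin{equation*}
f=\chi(t-\varepsilon\psi)-\chi(-t-\varepsilon\psi).
\end{equation*}
Then $df$ is a nonnegative combination of $dt-\varepsilon d\psi$ and $dt+\varepsilon d\psi$. Hence $f_{1}\geq 0$ and $|f_{2}|\leq C\varepsilon f_{1}$ for small $\varepsilon$. Outside $B'$ we have $f_{1}>0$ and $f_{2}=0$.

Since $\kappa_{1}>0$ everywhere and $\kappa_{2}<0$ on $\overline{B'}$, there is $\delta>0$ with the following property. In the cone $\mathcal{C}=\{|p|\leq\delta|\xi|^{2}\}$ we have $|\xi_{1}|\geq\delta|\xi|$, and in the part of $\mathcal{C}$ over $B'$ we also have $|\xi_{2}|\geq\delta|\xi|$. We may therefore fix $\varepsilon$ so small that
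\begin{equation*}
E:=-\xi_{1}H_{p}f+2f_{1}p=2\kappa_{1}\xi_{2}(f_{1}\xi_{2}-f_{2}\xi_{1})\geq 0\quad\text{in }\mathcal{C}.
\end{equation*}
The function $f$ vanishes on a neighborhood of $z_{0}$ which is independent of $U$. Choose a smaller neighborhood $B$, and a smooth $\omega\geq 0$ which vanishes near $\overline{B}$ and equals $1$ on $\supp f$.

Let $s$ be a smooth function of $\xi_{1}/|\xi|$ which equals $\sgn\xi_{1}$ near $\mathcal{C}$ and vanishes near $\xi_{1}=0$. For a constant $\Lambda$, put
\begin{equation*}
\lambda=\frac{2f_{1}s}{\xi_{1}}+\frac{\Lambda\omega p}{|\xi|^{3}},
\end{equation*}
\begin{equation*}
Q=H_{p}(-sf)+\lambda p=\frac{s}{\xi_{1}}E-fH_{p}s+\frac{\Lambda\omega p^{2}}{|\xi|^{3}}.
\end{equation*}
In $\mathcal{C}$ we have $Q=E/|\xi_{1}|+\Lambda\omega p^{2}|\xi|^{-3}\geq 0$. The first two terms of $Q$ are $O(|\xi|)$ and are supported over $\supp f$. So for large $\Lambda$ we have $Q\geq\omega|\xi|$ outside $\mathcal{C}$. Thus $Q$ is nonnegative and homogeneous of degree one. Over the complement of $B'$ it vanishes only where $p=\xi_{2}=0$, that is, on
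\begin{equation*}
\mathcal{F}=\{K=0,\ \xi_{2}=0\}.
\end{equation*}

Positivity on $\mathcal{F}$ comes from the analogue of the multiplier of [9], namely
\begin{equation*}
b=|\xi|^{-3/2}(K_{1}\xi_{1}-K_{2}\xi_{2}).
\end{equation*}
On $\mathcal{F}$ we have $dp=\kappa_{1}^{-1}\xi_{1}^{2}\,dK$, so that
\begin{equation}\label{fold}
H_{p}=-\kappa_{1}^{-1}\xi_{1}^{2}(K_{1}\partial_{\xi_{1}}+K_{2}\partial_{\xi_{2}})\quad\text{on }\mathcal{F}.
\end{equation}
It follows that
\begin{equation*}
H_{p}b=\kappa_{1}^{-1}\big(\tfrac{1}{2}K_{1}^{2}+K_{2}^{2}\big)|\xi|^{1/2}>0\quad\text{on }\mathcal{F}.
\end{equation*}
Let $q=-sf+\phi_{1}b$. We claim that
\begin{equation}\label{pos}
H_{p}q+\lambda p+C\geq c\big(\phi_{1}^{2}|\xi|^{1/2}+\phi_{2}^{2}|\xi|\big),\qquad|\xi|\geq 1,
\end{equation}
with $c>0$. Over $B'$ this follows from $Q\geq 0$. In a conic neighborhood of $\mathcal{F}$ we have $\phi_{1}=1$, $\phi_{2}=0$, $Q\geq 0$, and $H_{p}b\geq c|\xi|^{1/2}$. On the remaining set $Q\geq c|\xi|$, which dominates $H_{p}(\phi_{1}b)=O(|\xi|^{1/2})$. The inequality $Q\geq 0$ holds for each $U$, and the strict inequalities are stable under perturbation. Hence the constants in (\ref{pos}) are uniform.

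Cut off $q$ and $\lambda$ for small $\xi$ and outside a neighborhood of $\overline{\Omega}$. Let $A$ and $R$ be pseudodifferential operators, of orders $0$ and $-1$, with these symbols modulo one order less. Both symbols vanish near $\overline{B}$, so the kernels may be taken to be supported outside $B$ in each variable. The operator $T=i[A,P]-RP$ has symbol $H_{p}q+\lambda p$ over $\Omega$, modulo $S^{0}_{1,0}$. Since $P$ is self-adjoint,
\begin{equation*}
|(T\rho,\rho)|=|i(AP\rho,\rho)-i(A\rho,P\rho)-(RP\rho,\rho)|\leq C\|P\rho\|_{L^{2}(\Omega-B)}\|\rho\|.
\end{equation*}

The sharp G\aa rding inequality [8, theorem 18.1.14] states that the real part of an operator with nonnegative symbol in $S^{1}_{1,0}$ is bounded below on $L^{2}$. Together with (\ref{pos}) it gives
\begin{equation*}
\mathrm{Re}\,(T\rho,\rho)\geq c\big(\|\phi_{1}\rho\|_{1/4}^{2}+\|\phi_{2}\rho\|_{1/2}^{2}\big)-C\|\rho\|^{2},
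\end{equation*}
and (\ref{basic}) follows. The constants in the symbol calculus and in the G\aa rding inequality involve finitely many derivatives of the symbols. Their number depends only on the dimension and on the orders, which are fixed. This determines $r$.\qed

\section{The Counting Procedure}

We now show that a second immersion with the same metric can be destroyed by a small perturbation of the first. We have no control over how the second immersion depends on the perturbation. For this reason we introduce so many perturbations that two of the corresponding immersions must almost coincide around the island.\medskip

\noindent\textbf{Proposition 3.1.} \textit{Let $u_{0}$ be a smooth immersion with an island $D$, and let $\tu_{0}$ be a $C^{r}$ immersion with the same metric. Suppose that their second fundamental forms satisfy $\widetilde{h}_{0}\neq\pm h_{0}$ at an interior point $z_{0}$ of $D$. Then there are neighborhoods $\mathcal{N}$ of $u_{0}$ in $C^{\infty}$ and $\widetilde{\mathcal{N}}$ of $\tu_{0}$ in $C^{r}$ with the following property. Every $u\in\mathcal{N}$ has arbitrarily $C^{\infty}$-small perturbations, supported inside $D$, whose metrics are induced by no member of $\widetilde{\mathcal{N}}$.}\medskip

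\noindent\textit{Proof.} We apply $\S 2$ with $U_{0}=\tu_{0}$, and take $\widetilde{\mathcal{N}}$ to be a small ball. At $z_{0}$ the forms $h_{0}$ and $\widetilde{h}_{0}$ have the same negative determinant, so they are not proportional. Thus some asymptotic direction $Y$ of $\tu_{0}$ satisfies $h_{0}(Y,Y)\neq 0$.

For $U\in\widetilde{\mathcal{N}}$, let $(x,y)$ be asymptotic coordinates of $U$ centered at $z_{0}$, depending continuously on $U$, with $\partial_{x}$ close to the direction $Y$ at $z_{0}$. Scale them so that the square $S=[-1,1]^{2}$ is a small subset of the interior of $D$. If $S$, $\mathcal{N}$, and $\widetilde{\mathcal{N}}$ are small, the second fundamental form $h_{u}$ of each $u\in\mathcal{N}$ satisfies
\begin{equation}\label{nonas}
|h_{u}(\partial_{x},\partial_{x})|\geq c>0\quad\text{in }S.
\end{equation}
Let $\chi=\chi_{0}(x)\chi_{0}(y)$, where $\chi_{0}\in C_{c}^{\infty}(-1,1)$ equals $1$ on $[-\frac{1}{2},\frac{1}{2}]$. Choose $B'\subset\frac{1}{4}S$ and $\phi_{1},\phi_{2}$, independent of $U$, such that $\phi_{1}=1$ on $\supp(1-\chi)$ and $\phi_{2}=1$ on $\supp d\chi$. Let $B$ be given by lemma 2.3. Finally choose $\eta\in C_{c}^{\infty}(\Omega)$ equal to $1$ near $D$, and a closed annulus $\mathcal{A}\subset\Omega-D$ containing $\supp d\eta$. We may assume that each $u\in\mathcal{N}$ has $K>0$ on $\mathcal{A}$.

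We next define the perturbations. Fix $u\in\mathcal{N}$, with normal $n_{u}$, and an arbitrary integer $m\geq 4$. Constants may depend on $u$ and $m$, but not on the small parameter $\ell$. Let $J$ be the integer part of $\ell^{-1/4}$. On a fixed short segment in $B$ which is transverse to $\partial_{x}$ for all $U$, choose $J$ equally spaced points $z_{i}$. Fix a smooth $\varphi\geq 0$, not identically zero, supported in the unit disc. Put
\begin{equation*}
\varphi_{i}(z)=\ell^{m}\varphi\Big(\frac{z-z_{i}}{\ell}\Big),\qquad u_{\alpha}=u+\sum_{i=1}^{J}\alpha_{i}\varphi_{i}n_{u},\qquad\alpha\in\{0,1\}^{J}.
\end{equation*}
The supports are disjoint, and $u_{\alpha}\rightarrow u$ in $C^{m-1}$ as $\ell\rightarrow 0$, uniformly in $\alpha$. The metric of $u_{\alpha}$ is $g_{u}+2\sum\alpha_{i}e_{i}$, where $\supp e_{i}\subset\supp\varphi_{i}$ and
\begin{equation}\label{ei}
e_{i}=-\varphi_{i}h_{u}+O(\ell^{2m-2}),\qquad|\nabla^{j}e_{i}|\leq C\ell^{m-j}\quad(j\leq 2).
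\end{equation}
Suppose that for arbitrarily small $\ell$ every $u_{\alpha}$ is isometric to some $\tu_{\alpha}\in\widetilde{\mathcal{N}}$. Since $m$ is arbitrary, it is enough to derive a contradiction from this.

Near $\mathcal{A}$ all the $\tu_{\alpha}$ have the same smooth metric, of positive curvature, and they are bounded in $C^{r}$. For a constant unit vector $\nu$, the height $w=\tu_{\alpha}\cdot\nu$ satisfies Darboux's equation
\begin{equation}\label{darboux}
{\det}_{g}\nabla^{2}w=K(1-|\nabla w|^{2}).
\end{equation}
This equation is uniformly elliptic where $\nu$ is close to the normal. Interior Schauder estimates show that the $\tu_{\alpha}$ are bounded in $C^{j}(\mathcal{A})$ for every $j$, independently of $\ell$ and $\alpha$.

A bounded subset of $C^{j}(\mathcal{A})$ can be covered by $\exp(C\tau^{-2/(j-2)})$ sets of diameter $\tau$ in $C^{2}(\mathcal{A})$; see [10]. Take $\tau=\ell^{m+1}$, and take $j$ so large that $2(m+1)/(j-2)<1/4$. Let $\Pi$ be an orthogonal projection of finite rank in $L^{2}(\Omega,\R^{3})$, independent of $\ell$, which will be chosen below. The vectors $\Pi(\eta\tu_{\alpha})$ can be covered by $C\tau^{-\mathrm{rank}\,\Pi}$ sets of diameter $\tau$. For small $\ell$ the product of the two covering numbers is less than $2^{J}$. Hence there exist $\alpha\neq\beta$ such that, with $v=\eta(\tu_{\alpha}-\tu_{\beta})$,
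\begin{equation}\label{pigeon}
|\tu_{\alpha}-\tu_{\beta}|_{C^{2}(\mathcal{A})}\leq\tau,\qquad\|\Pi v\|\leq\tau.
\end{equation}

From now on $U=\frac{1}{2}(\tu_{\alpha}+\tu_{\beta})\in\widetilde{\mathcal{N}}$. The metric is quadratic in the immersion, so $2\sym(dU\cdot d(\tu_{\alpha}-\tu_{\beta}))$ is exactly the difference of the two metrics. Therefore
\begin{equation*}
\sym(dU\cdot dv)=\sum\epsilon_{i}e_{i}+e_{*},\qquad\epsilon_{i}=\alpha_{i}-\beta_{i},\qquad|e_{*}|_{C^{2}}\leq C\tau.
\end{equation*}
Write $v=dU(V)+\rho n$ and $N=\|v\|+\tau$. By (\ref{lin}), the $L^{2}$ norm of $P\rho-\sum\epsilon_{i}\mathcal{G}e_{i}$ is at most $CN$. The $e_{i}$ are supported in $B$, so lemma 2.3 and Korn's inequality give
\begin{equation}\label{outer}
\|\phi_{1}\rho\|_{1/4}+\|\phi_{2}\rho\|_{1/2}\leq CN,\qquad\|V\|_{1}\leq C(N+J\ell^{m+1}).
\end{equation}

We now bound $N$ from above. Let $\mu\,dxdy$ be the area element of $U$. In asymptotic coordinates
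\begin{equation*}
\pm\mu P=\partial_{x}|K|^{1/2}\partial_{y}+\partial_{y}|K|^{1/2}\partial_{x}.
\end{equation*}
The substitution $\varrho=|K|^{1/4}\rho$ removes the first order terms, and we find
\begin{equation}\label{wave}
\varrho_{xy}=\sum\epsilon_{i}G_{i}+G_{*}\quad\text{in }S,\qquad\|G_{*}\|\leq CN,
\end{equation}
where $G_{i}=\pm\frac{1}{2}\mu|K|^{-1/4}\mathcal{G}e_{i}$. Let $I_{x}$ and $I_{y}$ denote integration from $-1$ in $x$ and in $y$. Then
\begin{equation}\label{repr}
\chi\varrho=I_{x}(\chi_{x}\varrho)+I_{y}(\chi_{y}\varrho)+I_{x}I_{y}(\chi G_{*}-\chi_{xy}\varrho)+\sum\epsilon_{i}I_{x}I_{y}G_{i}.
\end{equation}
The operators $I_{x}$ and $I_{y}$ are bounded on $L^{2}(S)$ and $H^{1}(S)$, hence on $H^{1/4}(S)$. Their product maps $L^{2}(S)$ to $H^{1}(S)$. By (\ref{outer}), the first three terms of (\ref{repr}) are bounded by $CN$ in $H^{1/4}(S)$.

By (\ref{ei}) we have $|I_{x}I_{y}G_{i}|\leq C\ell^{m}$ everywhere. Outside two strips of width $O(\ell)$ through $z_{i}$, this function equals either $0$ or $\iint G_{i}$. The latter is $O(\ell^{m+2})$, as one sees by integrating by parts twice. Thus $\|I_{x}I_{y}G_{i}\|\leq C\ell^{m+1/2}$. Combining these facts with (\ref{outer}), we can write $v=v_{1}+v_{2}$ in $\Omega$, with
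\begin{equation*}
\|v_{1}\|_{1/4}\leq C_{1}(N+J\ell^{m+1}),\qquad\|v_{2}\|\leq C_{1}J\ell^{m+1/2}.
\end{equation*}
The constant $C_{1}$ does not depend on $\Pi$. By Rellich's theorem we may choose $\Pi$ so that $1-\Pi$ has norm at most $1/(2C_{1})$ from $H^{1/4}(\Omega)$ to $L^{2}(\Omega)$. Then (\ref{pigeon}) gives $N\leq 2\tau+\frac{1}{2}N+CJ\ell^{m+1/2}$, that is,
\begin{equation}\label{upper}
N\leq C\ell^{m+1/4}.
\end{equation}

Lastly we bound $N$ from below. Choose $i$ with $\epsilon_{i}\neq 0$, and let $y_{i}=y(z_{i})$. On $\supp e_{i}$ we have $|y-y_{i}|\leq C_{2}\ell$. Fix $\theta\in C_{c}^{\infty}(\R)$ with $\theta(s)=s^{2}/2$ for $|s|\leq C_{2}$, and set
\begin{equation*}
\theta_{\ell}(y)=\theta\Big(\frac{y-y_{i}}{\ell}\Big),\qquad\sigma=\chi_{0}(x)\theta_{\ell}(y).
\end{equation*}
The numbers $y(z_{j})$ are separated by $c/J$, so $\sigma G_{j}=0$ for $j\neq i$. The norm of $\theta_{\ell}'$ in $H^{-1/2}(\R)$ is at most the homogeneous $H^{1/2}$ norm of $\theta_{\ell}$, which is independent of $\ell$. Multiply (\ref{wave}) by $\sigma$ and use (\ref{outer}) to obtain
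\begin{equation*}
\Big|\iint\sigma G_{i}\Big|\leq\Big|\iint\chi_{x}\varrho\,\theta_{\ell}'\Big|+CN\leq C\|\phi_{2}\rho\|_{1/2}+CN\leq CN.
\end{equation*}
On the other hand, in terms of the components of a tensor $e$, the principal part of $\mathcal{G}e$ is
\begin{equation*}
-\mu^{-2}(\partial_{y}^{2}e_{11}-2\partial_{x}\partial_{y}e_{12}+\partial_{x}^{2}e_{22}).
\end{equation*}
On $\supp e_{i}$ we have $\sigma_{x}=0$, $\sigma_{y}=O(\ell^{-1})$, and $\sigma_{yy}=\ell^{-2}$. Integrating by parts, and using (\ref{nonas}) and (\ref{ei}), we find
\begin{equation*}
\Big|\iint\sigma G_{i}\Big|=\frac{1}{2\ell^{2}}\Big|\iint\frac{\varphi_{i}\,h_{u}(\partial_{x},\partial_{x})}{\mu|K|^{1/4}}\Big|+O(\ell^{m+1})\geq c\ell^{m}.
\end{equation*}
Hence $N\geq c\ell^{m}$, which contradicts (\ref{upper}) for small $\ell$.\qed

\section{Unique Continuation}

In this section $u$ is a smooth immersion, $\tu$ is a $C^{r}$ immersion with the same metric, and $O$ is the interior of the set $\{u=\tu\}$. Let $z_{0}\in\overline{O}$ be an interior point of the surface. Put $w=u\cdot n(z_{0})$, $\widetilde{w}=\tu\cdot n(z_{0})$, and $\zeta=\widetilde{w}-w$. Subtracting the two equations (\ref{darboux}) gives
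\begin{equation}\label{diff}
A^{ij}\nabla_{i}\nabla_{j}\zeta+K\nabla(w+\widetilde{w})\cdot\nabla\zeta=0,
\end{equation}
where $A$ is the cofactor tensor of $\frac{1}{2}\nabla^{2}(w+\widetilde{w})$. At $z_{0}$ it agrees to first order with the tensor $a$ of $u$.

If $\zeta=0$ near $z_{0}$, then $z_{0}\in O$. Indeed, the formula $\nabla^{2}w=(1-|\nabla w|^{2})^{1/2}h$ shows that the second fundamental forms agree near $z_{0}$, and Bonnet's theorem applies.

Near a point where $K=0$ and $dK\neq 0$, we let $X_{2}$ be the principal direction of the curvature which vanishes at that point.\medskip

\noindent\textbf{Lemma 4.1.} $i)$ \textit{The set $O$ contains every component of $\{K>0\}$ which it meets.}

$ii)$ \textit{Suppose that $K(z_{0})=0$ and $X_{2}K(z_{0})\neq 0$. Let $\phi$ be smooth, with $\phi=0$ and $d\phi=-dK$ at $z_{0}$. If $O$ contains $\{\phi>0\}$ near $z_{0}$, then $z_{0}\in O$.}\medskip

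\noindent\textit{Proof.} If $z_{0}\in\overline{O}$ and $K(z_{0})>0$, then (\ref{diff}) is elliptic in a disc about $z_{0}$, and $\zeta$ vanishes on an open subset of this disc. Unique continuation for second order elliptic equations gives $z_{0}\in O$. This proves $(i)$.

For $(ii)$ we use H\"{o}rmander's theorem [7, theorem 8.9.1], in the following form. Consider a second order equation with real $C^{1}$ principal part $p$ and bounded lower order coefficients. Suppose that $\{\phi=0\}$ is noncharacteristic at $z_{0}$, and that $H_{p}^{2}\phi>0$ at all real $\xi\neq 0$ over $z_{0}$ with $p=H_{p}\phi=0$. Then a $C^{2}$ solution which vanishes for $\phi>0$ vanishes near $z_{0}$. (The condition on nonreal double roots is void for a real quadratic.)

In our case $p(d\phi)=\kappa_{1}(X_{2}K)^{2}\neq 0$. Over $z_{0}$ the equation $p=0$ means $\xi_{2}=0$, and there (\ref{fold}) gives $H_{p}^{2}\phi=2\xi_{1}^{2}(X_{2}K)^{2}>0$.\qed

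\noindent\textit{Proof of theorem} 1.3. Let $k=r+1$. Let $\mathcal{X}$ be either $\mathcal{U}(M)$, or a small $C^{\infty}$ neighborhood of a given member of $\mathcal{U}(M)$ among the immersions which agree with it outside its islands. In both cases $\mathcal{X}$ is a Baire space. Let $\mathcal{P}\subset\mathcal{X}\times C^{k}(M,\R^{3})$ be the set of isometric pairs $(u,\tu)$ for which $\widetilde{h}\neq\pm h$ at some point where $K<0$.

Given a pair in $\mathcal{P}$, take $\mathcal{N}$ and $\widetilde{\mathcal{N}}$ from proposition 3.1. Choose a ball $\mathcal{B}$ about $\tu$ in $C^{k}$ whose closure in $C^{r}$ lies in $\widetilde{\mathcal{N}}$. This closure is compact in $C^{r}$. Hence the members of $\mathcal{N}\cap\mathcal{X}$ which are isometric to one of its elements form a relatively closed set. By proposition 3.1 this set has no interior in $\mathcal{X}$. Since $\mathcal{P}$ is second countable, it is covered by countably many of the sets $\mathcal{N}\times\mathcal{B}$. Its projection to $\mathcal{X}$ is therefore of first category.

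Let $u$ lie outside this projection, and let $\tu\in C^{k}$ have the same metric. Inside each island $\widetilde{h}=\pm h$, with a constant sign. So $\tu$ is congruent to $u$ on each island, and we may assume that $\tu=u$ on one of them, say $D$. The field $X_{2}$ has no zeros in $D$, so it cannot be tangent to all of $\partial D$. Thus $X_{2}K\neq 0$ at some point of $\partial D$.

By lemma 4.1, $\tu=u$ on the connected set $\{K>0\}$. On any other island $\tu=T\circ u$, where the isometry $T$ preserves the 2-jet of $u$ along the boundary. Since $h\neq 0$ there, $T$ is the identity.\qed

For theorem 1.2 we must also continue across regions of negative curvature. Call a point \textit{regular} if either $K\neq 0$ there, or else $dK\neq 0$ and $X_{2}K$, $X_{2}X_{2}K$ do not both vanish. The case $X_{2}K\neq 0$ of the energy argument below is classical (see [16]).\medskip

\noindent\textbf{Lemma 4.2.} \textit{Let $\tu$ be smooth and let $z_{0}$ be a regular point of $u$. Suppose that near $z_{0}$ the set $O$ contains one side of a smooth curve through $z_{0}$, whose tangent at $z_{0}$ is not asymptotic. Then $z_{0}\in O$.}\medskip

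\noindent\textit{Proof.} Let the given side be $\{y<0\}$. The curve is noncharacteristic for (\ref{diff}). If $K(z_{0})\neq 0$ the equation is elliptic or strictly hyperbolic, and the result is standard. Assume then that $K(z_{0})=0$.

If $K\leq 0$ on $\{y<0\}$ near $z_{0}$, then $dK$ is a positive multiple of $dy$ at $z_{0}$, and lemma 4.1 $(ii)$ applies. Otherwise lemma 4.1 $(i)$ shows that $\zeta=0$ on $\{K\geq 0\}$ near $z_{0}$, which we now assume. If $X_{2}K(z_{0})\neq 0$, we replace $y$ by $-K$.

Choose a second coordinate $x$, vanishing at $z_{0}$, with $A(dx,dy)=0$. Then (\ref{diff}) becomes
\begin{equation*}
\zeta_{yy}=b\zeta_{xx}+c_{1}\zeta_{x}+c_{2}\zeta_{y}.
\end{equation*}
Since $\zeta$ vanishes to infinite order on $\{K=0\}$, the coefficient $b$ is a smooth positive multiple of $-K$. In the region $\{y>0,\ b>0\}$ we have $|\nabla\zeta|\leq C_{j}\min(y,b)^{j}$ for every $j$. There the energy $\mathcal{E}=\zeta_{y}^{2}+b\zeta_{x}^{2}$ satisfies
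\begin{equation*}
\mathcal{E}_{y}-(2b\zeta_{x}\zeta_{y})_{x}\leq\Big(\frac{|b_{y}|}{b}+\frac{C}{\sqrt{b}}\Big)\mathcal{E},\qquad|2b\zeta_{x}\zeta_{y}|\leq\sqrt{b}\,\mathcal{E}.
\end{equation*}
It suffices to find a locally Lipschitz weight $W>0$, bounded by a power of $\min(y,b)^{-1}$, such that
\begin{equation}\label{weight}
\frac{W_{y}+\sqrt{b}\,|W_{x}|}{W}+\frac{|b_{y}|}{b}+\frac{C}{\sqrt{b}}\leq 0.
\end{equation}
Indeed, if $\delta$ is so small that $b\leq 1$, then the integral of $W\mathcal{E}$ in $x$ over $\{|x|<\delta-y,\ b>0\}$ is nonincreasing in $y$. It tends to zero as $y\rightarrow 0$, so $\zeta=0$ near $z_{0}$.

If $X_{2}K(z_{0})\neq 0$, then $b$ is a positive multiple of $y$, and we take $W=y^{-L}$ with $L$ large.

Suppose that $X_{2}K(z_{0})=0$. Along $\{K=0\}$ the field $\partial_{y}$ lies in the range of $A$, so it is parallel to $X_{2}$ there. Regularity then gives $b_{y}=0$, $b_{x}\neq 0$, and $\beta:=b_{yy}\neq 0$ at $z_{0}$. Consequently $|x|\leq C(b+y^{2})$ and $b_{y}=\beta y+O(b+y^{2})$. With $\tau=b/y^{2}$, the last two terms of (\ref{weight}) are at most $C(1+\tau^{-1})/y$. Where $\tau<\varepsilon$ we have
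\begin{equation*}
y\tau_{y}=\beta+O(\varepsilon+y),\qquad y\sqrt{b}\,|\tau_{x}|=O(\sqrt{\varepsilon}).
\end{equation*}
Fix $\varepsilon$ and $\delta$ small, and take
\begin{equation*}
W=y^{-L}\min(\tau,\varepsilon)^{-L'\sgn\beta}.
\end{equation*}
The first term of (\ref{weight}) equals $-L/y$ where $\tau>\varepsilon$. It is at most $-L/y-L'|\beta|/(2\tau y)$ where $\tau<\varepsilon$. So (\ref{weight}) holds if first $L'$ and then $L$ is chosen large.\qed

\section{Construction of the Surfaces}

\noindent\textit{Proof of theorem} 1.1. Let $\beta(x)=e^{-1/x^{2}}\cos(1/x)$, and consider the graph of
\begin{equation*}
F=\frac{x^{2}}{2}+\frac{y^{4}}{12}-\frac{\beta(x)y^{2}}{2}.
\end{equation*}
The origin is not a flat point. We have $\det\nabla^{2}F=G(x,y^{2})$, where
\begin{equation*}
G(x,s)=\big(1-\tfrac{1}{2}s\beta''\big)(s-\beta)-s(\beta')^{2}.
\end{equation*}
Near the origin $G_{s}>0$ and $G(x,0)=-\beta(x)$. By the implicit function theorem, $K$ is a smooth positive multiple of $y^{2}-\beta_{1}(x)$, where $\beta_{1}$ is a smooth positive multiple of $\beta$. The zeros of $\beta$ other than $x=0$ are simple. Thus $\{K\leq 0\}$ consists of the origin and a sequence of islands $D_{j}$, one over each interval on which $\beta>0$.

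Choose $d_{i}\downarrow 0$ with $\beta(d_{i})<0$, and let $S_{i}=(-d_{i},d_{i})^{2}$. Surround the islands by disjoint closed discs $M_{j}$ which shrink to the origin and miss every $\partial S_{i}$. By theorem 1.3 there is a perturbation supported in $D_{j}$, with $C^{j}$ norm less than $2^{-j}$, after which $M_{j}$ is uniquely determined in the class $C^{k}$. We take it small enough to preserve the sign of $K$ and to keep the surface a graph. Adding all these perturbations produces a $C^{\infty}$ embedding $u$, with the same Taylor series at the origin as before.

Let $\tu$ be a $C^{k}$ immersion of $S_{i}$ with the same metric as $u$. On each $M_{j}\subset S_{i}$ we have $\tu=T_{j}\circ u$ for some isometry $T_{j}$, and we may assume that one of the $T_{j}$ is the identity. The set $S_{i}\cap\{K>0\}$ is connected, so $\tu=u$ there by lemma 4.1 $(i)$. Hence every $T_{j}$ is the identity, and $\tu=u$ on $S_{i}$.\qed

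The proof of theorem 1.2 requires two local models. The first creates an island.\medskip

\noindent\textbf{Lemma 5.1.} \textit{In any neighborhood of a point where $K>0$, there is an arbitrarily $C^{1}$-small, compactly supported perturbation which changes the set $\{K\leq 0\}$ only by adding one island.}\medskip

\noindent\textit{Proof.} After an affine transformation the surface is the graph of $F=\frac{1}{2}(x^{2}+y^{2})+O(|(x,y)|^{3})$. Choose $\chi,\psi\in C_{c}^{\infty}(\R)$ such that $\chi(s)=1-s^{2}$ for $|s|\leq\frac{3}{4}$ and $0\leq\chi<\frac{1}{2}$ elsewhere, while $\psi''(y)=2-y^{2}$ for $|y|\leq\frac{5}{4}$ and $\psi''<1$ elsewhere.

Let $w=-\chi(\varepsilon x)\psi(y)$ and $s=\varepsilon x$. As $\varepsilon\rightarrow 0$, the function $\det(I+\nabla^{2}w)$ converges to $1-\chi(s)\psi''(y)$, in $C^{1}$ with respect to $(s,y)$. The limit is nonpositive exactly on a convex disc, and has zero as a regular value. Fix a small $\varepsilon$. Then $F+\delta^{2}w(x/\delta,y/\delta)$ has the required property for all small $\delta$.\qed

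The second model will contain all points at which no principal curvature is positive. Let $Q_{s}=[-s,s]^{2}$ and
\begin{equation*}
f(x)=-(1+2x^{2})^{1/4},\qquad f''(x)=(x^{2}-1)(1+2x^{2})^{-7/4}.
\end{equation*}
We have $f''\geq-1$ and $\int_{2}^{\infty}\sqrt{f''}=\infty$. Hence there are $R>4$, $R'>R+3$, and a smooth function $\phi:[2,R']\rightarrow[0,4]$, vanishing only at the endpoints, such that $\phi=4$ on $[R,R+3]$ and $(\phi')^{2}\leq\frac{1}{2}f''$. On the graph of $f(x)+f(y)$, all of the arcs
\begin{equation}\label{long}
x=2-s\phi(y),\qquad 2\leq y\leq R',\qquad 0\leq s\leq 1,
\end{equation}
then have positive normal curvature.\medskip

\noindent\textbf{Lemma 5.2.} \textit{There is a function $F\in C^{\infty}(\R^{2})$ which equals $f(x)+f(y)$ on $Q_{R'+1}$, equals $-\log|(x,y)|$ plus a constant outside a compact set, and whose Hessian has a positive eigenvalue at every point outside $Q_{1}$.}\medskip

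\noindent\textit{Proof.} Let $\rho=|(x,y)|$ and $F_{0}=f(x)+f(y)$. The Hessian of $F_{0}$ has a positive eigenvalue outside $Q_{1}$. For large $\rho$, each of the functions $F_{0}$ and $F_{1}=-\rho^{1/2}$ satisfies
\begin{equation*}
\rho^{2}\partial_{\rho}^{2}F_{i}\geq c\rho^{1/2},\qquad|F_{i}|+|\rho\partial_{\rho}F_{i}|\leq C\rho^{1/2}.
\end{equation*}
We may therefore pass from $F_{0}$ to $F_{1}$, keeping $\partial_{\rho}^{2}F>0$, by means of a cut-off function of $\delta\log\rho$ with $\delta$ small. Farther out we take $F$ radial, with $\partial_{\rho}^{2}F>0$ and with $\partial_{\rho}F$ eventually equal to $-1/\rho$.\qed

\noindent\textit{Proof of theorem} 1.2. We modify the given immersion $u$ of $M$ in three steps, each arbitrarily small in $C^{1}$, and keep the notation $u$ after each step. We use the fact that the second fundamental form of $u+wn$ is a positive multiple of
\begin{equation}\label{normal}
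h+\nabla^{2}w+O(|w|+|\nabla w|),
\end{equation}
where the error does not involve $\nabla^{2}w$. This follows by pairing $\nabla^{2}(u+wn)$ with the normal vector of $u+wn$ whose component along $n$ is one.

\textit{Step} 1. Choose a radial function $\Phi\in C^{\infty}(\R^{2}-0)$ which vanishes for $\rho\geq 2$, such that $\Delta\Phi\geq 0$, and $\Delta\Phi=1$ for $0<\rho\leq 1$. Near the origin $\Phi$ is $-c_{0}\log\rho$ plus a smooth function, with $c_{0}>0$. Let $\{p_{i}\}$ be a maximal $d$-separated subset of $M$, and put
\begin{equation*}
w=\Lambda d^{2}\sum_{i}\Phi\big(\mathrm{dist}(\cdot,p_{i})/d\big).
\end{equation*}
The supports have bounded overlap, and $\Delta w\geq\Lambda-O(\Lambda d^{2})$ away from the $p_{i}$. Fix $\Lambda>2+\max|\tr h|$. At distance at least $d^{3/2}$ from all the $p_{i}$ we have $|w|+|\nabla w|=O(d^{1/2})$. For small $d$ the form (\ref{normal}) has positive trace there, so $u+wn$ has a positive principal curvature.

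Near $p_{i}$, view $u+wn$ as a graph over the tangent plane of $u$. Divide the horizontal coordinates by $d^{3/2}$ and the height by $c_{0}\Lambda d^{2}$. Up to an additive constant, the rescaled function converges to $-\log\rho$ in $C^{2}$ on compact subsets of $\R^{2}-0$ as $d\rightarrow 0$. Using a cut-off function on a fixed large annulus, we replace it inside this annulus by the function $F$ of lemma 5.2. For small $d$ the Hessian keeps a positive eigenvalue on the annulus. In the original scale the inserted piece has slope $O(d^{1/2})$.

The new surface is $C^{1}$-close to the old one. It contains finitely many affine images of the graph of $f(x)+f(y)$ over $Q_{R'+1}$, which we call \textit{hills}. It has a positive principal curvature at every point outside their central squares $Q_{1}$. Note that asymptotic directions and the sign of $K$ are affine invariants. In each hill the four squares $\{2\leq|x|,|y|\leq R'\}$ will be called the \textit{corners}. On them $K>0$.

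\textit{Step} 2. By a \textit{sweep} we mean a family of arcs which has the form (\ref{long}) in some coordinate system, with $\phi$ any function vanishing exactly at the endpoints of its interval and with $s$ in a compact interval containing $0$, such that all the arcs have positive normal curvature. The arc $s=0$ is its \textit{base}.

Each hill carries the sweep (\ref{long}) and its three rotations, whose bases lie in the corners. Together with the corners they cover $Q_{R+3}-Q_{R}$. Every point outside the squares $Q_{R+2}$ is interior to a small sweep which avoids these squares. Finitely many such sweeps cover the complement of the interiors of the squares $Q_{R+3}$.

The directions of positive normal curvature form a nonempty open cone at each point outside the squares $Q_{R+2}$. So any two such points can be joined there by a chain of arcs of positive normal curvature. We may thus enlarge the collection of bases of the small sweeps to a finite collection of such arcs $\gamma_{j}$, whose union $\Gamma$ is connected and meets every corner.

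Let $\delta_{j}$ be the signed distance to a slight extension of $\gamma_{j}$. Let $\chi_{j}\geq 0$ be a cut-off function equal to $1$ on $\gamma_{j}$, supported near $\gamma_{j}$ and outside the squares $Q_{R+2}$. Perturb the surface in the normal direction by
\begin{equation*}
w=\varepsilon\sum_{j}\chi_{j}\big(\delta_{j}^{2}+\varepsilon^{2}L^{-2}\big)^{1/2}.
\end{equation*}
Then $|w|+|\nabla w|=O(\varepsilon)$. The form (\ref{normal}) is at least $h-O(\varepsilon)g$ everywhere, and at least $h+L\,d\delta_{j}^{2}-O(\varepsilon)g$ along $\gamma_{j}$. Choose $L$ large and then $\varepsilon$ small. All the sweeps remain sweeps, and now $K>0$ on $\Gamma$ as well as on the corners.

\textit{Step} 3. Where $h\neq 0$, each of the conditions $K=dK=0$ and $K=X_{2}K=X_{2}X_{2}K=0$ has codimension three in the space of 4-jets. In each $Q_{R+2}$ all points are regular, except the four vertices of $Q_{1}$. By Thom's transversality theorem, a $C^{\infty}$-small perturbation supported outside the squares $Q_{R+1}$ makes every point of $M$ regular, except for these vertices.

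Next use lemma 5.1 to insert a small island near the point $(3,3)$ of one hill. This does not affect $\Gamma$ or the sweeps. Finally, by theorem 1.3, perturb inside this island so that a small closed disc around it is uniquely determined.

Now let $\tu$ be a smooth immersion of $M$ with the same metric as $u$. After an isometry of $\R^{3}$, the set $O$ of $\S 4$ contains a neighborhood of the island. By lemma 4.1 $(i)$ it contains $\Gamma$ and all the corners, and hence the base of every sweep.

It follows that $O$ contains every sweep. Otherwise there would be a first arc, counting from the base, which is not contained in $O$. Its endpoints lie in $O$, and so does one side of it, contradicting lemma 4.2. Thus $O$ contains the complement of the squares $Q_{R}$.

It remains to enter the hills. By lemma 4.1 $(i)$, the set $O$ contains the four quadrants $\{1<|x|,|y|<R+1\}$. The segments $\{x=\pm 1,\ 1<y<R+1\}$ are not asymptotic, so they lie in $O$ by lemma 4.2. Suppose that the strip between them has a point outside $O$, and choose such a point with $y$ maximal. The horizontal line through it is not asymptotic, since $f''(x)<0$ for $|x|<1$, and $O$ contains its upper side. This contradicts lemma 4.2.

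The other three strips are treated in the same way. Lemma 4.2, applied on a side of $Q_{1}$, then shows that $O$ meets the interior of $Q_{1}$, where $K>0$. By lemma 4.1 $(i)$ it contains this interior. Therefore $O$ is dense in $M$, and $\tu=u$.\qed

\section*{References}

\begin{enumerate}
\item Alexandrov, A. D.: On a class of closed surfaces. Mat. Sbornik \textbf{4} (46), 69-77 (1938).

\item Cohn-Vossen, S.: Zwei S\"{a}tze \"{u}ber die Starrheit der Eifl\"{a}chen. Nachr. Ges. Wiss. G\"{o}ttingen, 125-134 (1927).

\item Colin de Verdi\`{e}re, Y.: Spectral theory of pseudo-differential operators of degree 0 and application to forced linear waves. arXiv:1804.03367.

\item Efimov, N. V.: Qualitative problems of the theory of deformation of surfaces ``in the small''. Trudy Mat. Inst. Steklov. \textbf{30} (1949).

\item Ghomi, M., Qiu, H., Raffaelli, M., Zhang, Y.: Nonrigidity of smooth tight surfaces. arXiv:2611.17269.

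\item Han, Q., Khuri, M.: Rigidity in the class of orientable compact surfaces of minimal total absolute curvature. arXiv:1104.0474.

\item H\"{o}rmander, L.: Linear Partial Differential Operators. Springer-Verlag, Berlin, 1963.

\item H\"{o}rmander, L.: The Analysis of Linear Partial Differential Operators III. Springer-Verlag, Berlin, 1985.

\item Khuri, M.: Local solvability of a class of degenerate Monge-Amp\`{e}re equations and applications to geometry. arXiv:1003.2243.

\item Kolmogorov, A. N., Tikhomirov, V. M.: $\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces. Uspekhi Mat. Nauk \textbf{14} (2), 3-86 (1959).

\item Mandache, N.: Exponential instability in an inverse problem for the Schr\"{o}dinger equation. Inverse Problems \textbf{17}, 1435-1444 (2001).

\item Meziani, A.: Nonrigidity of a class of two dimensional surfaces with positive curvature and planar points. arXiv:0910.0572.

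\item Morawetz, C. S.: On the non-existence of continuous transonic flows past profiles I. Comm. Pure Appl. Math. \textbf{9}, 45-68 (1956).

\item Nirenberg, L.: Rigidity of a class of closed surfaces. Nonlinear Problems, Univ. of Wisconsin Press, Madison, 1963, 177-193.

\item OpenAI: A smooth metric with no local isometric immersion into three-space. Preprint, 2026.

\item Protter, M. H.: The Cauchy problem for a hyperbolic second order equation with data on the parabolic line. Canad. J. Math. \textbf{6}, 542-553 (1954).

\item Sabitov, I. Kh.: Local theory of bendings of surfaces. Geometry III, Encyclopaedia Math. Sci. \textbf{48}, Springer-Verlag, Berlin, 1992.

\item Sa Earp, R., Toubiana, E.: Discrete and nondiscrete isometric deformations of surfaces in $\R^{3}$. Sibirsk. Mat. Zh. \textbf{43}, no. 4 (2002).

\item Schilt, H.: \"{U}ber die isolierten Nullstellen der Fl\"{a}chenkr\"{u}mmung und einige Verbiegbarkeitss\"{a}tze. Compositio Math. \textbf{5}, 239-283 (1938).

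\item Usmanov, Z. D.: On Efimov surfaces that are rigid ``in the small''. Sb. Math. \textbf{187} (1996).
\end{enumerate}

\end{document}
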